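\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Gibbs Measures of Planar Two-Phase Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine {\em all} the Gibbs measures of a finite-range spin system on $\mathbb{Z}^2$ which has exactly two phases, both {\em exponentially mixing}: they are the convex combinations of these phases.
This extends the Aizenman--Higuchi theorem without any monotonicity, symmetry or low-temperature assumption, and proves for such systems the conjecture that planar Gibbs measures are periodic.
\end{abstract}

\section{Introduction}

Can a short-range translation-invariant interaction have a non-periodic equilibrium state?
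It can in dimension three, where the interface between two phases may be rigid \cite{Dob72}, and in dimension four there are even quasicrystalline states \cite{MT}.
In the plane, an interface is a line.
It is expected to fluctuate at any positive temperature, so that no boundary condition can hold it in place.\\

When the model has a special structure, this can be proven.
Aizenman \cite{Aiz80} and Higuchi \cite{Hig81} showed that every Gibbs measure of the nearest-neighbor Ising model is a convex combination of the plus and minus phases (see also \cite{CV12,GH00}).
The analogous result holds for the nearest-neighbor Potts models \cite{CDIV14,GM23}.
These proofs use the planarity of the interaction graph together with correlation inequalities, either for the spins or for a random-cluster representation.\\

When the interaction is arbitrary, the reference result is that of Dobrushin and Shlosman \cite{DS85}, which is restricted to very low temperatures.
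Coquille, Duminil-Copin, Ioffe and Velenik \cite[\S 1.3]{CDIV14} list as open both the extension to general finite-range interactions and the conjecture that planar models have finitely many extremal Gibbs measures, all periodic.
They name two obstacles: there is no non-perturbative definition of an interface, and the regions between interfaces do not have pure boundary conditions.
We overcome both for systems with two non-critical phases.\\

The statement needs only two notions, made precise in Section~\ref{sec:settings}.
An interaction {\em has two phases} if there are two distinct periodic Gibbs measures $\mu_+$ and $\mu_-$ of which every periodic Gibbs measure is a convex combination.
According to the Gibbs phase rule, this is the ordinary situation at a first-order transition.
A phase is {\em exponentially mixing} if the spins in two regions are independent up to an error, in total variation, which decays exponentially with their distance.
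Both notions concern only the bulk, whereas the conclusion covers all boundary conditions:

\begin{theorem}\label{th:main}
Consider a real-valued, translation-invariant, finite-range interaction on $\mathbb{Z}^2$ with finitely many spin values.
If it has two phases and both are exponentially mixing, then every Gibbs measure is a convex combination of these phases.
\end{theorem}

Since a limit of finite-volume measures is a Gibbs measure, compactness gives a finite-volume form:

\begin{corollary}
Under these hypotheses, for any finite set $A$ and any $\varepsilon>0$, the law of the spins of $A$ in a large enough volume is within $\varepsilon$ of a convex combination of $\mu_+$ and $\mu_-$, uniformly in the boundary condition.
\end{corollary}

The theorem fails in dimension three by \cite{Dob72}.
It does not settle the whole conjecture: mixing is an assumption, and Section~\ref{sec:one} uses that there are only two phases.
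We do not know whether it extends to three phases or more.\\

The proof translates the configuration inside a large random curve, at a cost which does not depend on the size of this curve.
Several of its ideas have a history.
Surgery on interfaces is the method of \cite{DS85}.
That a bounded cost forces extremal measures to coincide goes back to \cite{BLP79}.
Curves crossed by boundedly many interfaces appear in \cite{CDIV14}, and coarse graining uniform in the boundary condition in \cite{Pis96}.
Playing the finite energy of a one-dimensional boundary against mixing is in the spirit of \cite{MOS94}.\\

Here is the plan.
Section~\ref{sec:settings} gives the definitions and shows that, whatever the boundary condition, a large box is almost always {\em regular}.
Section~\ref{sec:one} proves that in a regular box each patch of a phase is connected, within this phase, to a larger patch.
Section~\ref{sec:all} iterates this over all scales to build the curve, and deduces Theorem~\ref{th:main}.

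\section{Settings}
\label{sec:settings}

Distances are taken in the sup norm.
We write $B(x,\rho)$ for the square of center $x$ and radius $\rho$, and $kB$ for the square $B$ dilated $k$ times about its center.
Centers and radii are rounded to the lattice without further mention.
We denote by $\partial V$ the set of sites at distance $1$ from $V$, by $T_v$ the translation by $v$, and by $C$ a constant which may change from line to line.\\

The inverse temperature is absorbed in the interaction.
For $V$ finite, $P_V^\xi$ denotes the Boltzmann distribution in $V$ with boundary condition $\xi$.
A {\bf Gibbs measure} has the $P_V^\xi$ as conditional distributions.
Every Gibbs measure is a mixture of extremal ones, and distinct extremal ones are mutually singular \cite[Theorems 7.7 and 7.26]{Geo11}.\\

From now on the hypotheses of Theorem~\ref{th:main} hold.
By grouping sites into blocks, we assume that interacting sets have diameter at most $1$ and that $\mu_+$ and $\mu_-$ are translation-invariant.
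The letter $i$ denotes a sign.
We fix a local function $f$ such that $\mu_\pm(f)=\pm1$.
The {\bf mean} of $f$ on a square is the average of its translates over the sites of this square.\\

There is $c>0$ such that, given all the others, a spin takes each value with probability at least $e^{-c}$.
This is the {\bf finite energy} property.
If $F^X$ is the set of configurations which can be modified on $X$ so as to belong to $F$, it yields $\mu_i(F^X)\leq e^{c|X|}\mu_i(F)$.

\begin{definition}[exponential mixing]
A measure $\mu$ is {\em exponentially mixing} if there are $C,m>0$ such that, for all disjoint finite sets $A$ and $A'$,
\begin{equation}\label{eq:mix}
\|\mu_{A\cup A'}-\mu_A\otimes\mu_{A'}\|\leq C\sum_{x\in A}e^{-m\,d(x,A')},
\end{equation}
where $\mu_A$ is the marginal on $A$ and $\|\cdot\|$ is the total variation distance.
\end{definition}

This is an averaged form of the weak mixing of \cite{Ale98}; see also \cite{BS95}.
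It holds, for example, for a Gibbs measure such that the clusters on which two independent samples disagree have exponential tails, as in the Ising phases at low temperature.
Indeed, exchanging the two samples on the clusters which meet $A$ preserves their joint law \cite{vdB93}, and changes nothing on $A'$ unless one of these clusters reaches $A'$.\\

For $A\subset V$, let $\Delta_i(A,V)$ be the total variation distance between the marginals of $P_V^\xi$ and $\mu_i$ on $A$.
It depends only on the spins of $\partial V$, and \eqref{eq:mix} gives
\begin{equation}\label{eq:delta}
\mu_i\big(\Delta_i(A,V)>a\big)\leq\frac{C}{a}\sum_{x\in A}e^{-m\,d(x,V^c)}.
\end{equation}

Let $s$ be a large even integer.
The horizontal and vertical lines through $s\mathbb{Z}^2$ form the {\bf grid}, which divides the plane into {\bf cells}.
Given the spins on the grid, the interiors of the cells are independent.
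The {\bf core} of a cell is the set of its sites at distance at least $\sqrt{s}$ from the grid.
A cell has {\bf label} $i$ if $\Delta_i(\textrm{core},\textrm{interior})\leq1/s$, and label $0$ if this holds for neither sign.
Labels depend only on the spins on the grid.
For large $s$ they are well defined, and under $\mu_i$ a cell has label $i$ with probability at least $1-1/s$.\\

Fix $\varepsilon>0$ and a scale $t$, very large compared with $s$ and $1/\varepsilon$.
Until the end of Section~\ref{sec:one}, {\em the unit of length is $t$ lattice steps}.
A square $B$ of radius $\rho$ is {\bf $i$-pure} if $\Delta_i(B,2B)\leq e^{-m\rho t/3}$.
This depends only on spins in $3B$.
By \eqref{eq:delta}, it fails under $\mu_i$ with probability at most $e^{-m\rho t/2}$ when $\rho\geq\varepsilon$.\\

A {\bf track} is a sequence of cells in which consecutive cells share a side or a corner.
It is a {\bf path} if they always share a side.
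Each step is drawn on $\mathbb{Z}^2$ from center to center, as a segment or as a staircase along the diagonal.
The length of a track is $s/t$ times its number of terms.
A {\bf fence} is a set of steps taken from at most $1/\varepsilon$ tracks of total length at most $1/\varepsilon$.
It {\bf encloses} the bounded components of the complement of its drawing.
Its {\bf $i$-cost} is $s/t$ times the number of its cells whose label is not $i$.

\begin{definition}[regular window]
A {\em window} is a square $B(z,10)$.
It is {\em regular} if the following hold inside it, for both signs $i$.
\begin{description}
\item[R1.] The cells with label $0$ cover an area at most $\varepsilon$.
\item[R2.] On any square, the means of $f$ and of the label differ by at most $\varepsilon$ divided by the area of the square.
\item[R3.] Let $B$ be an $i$-pure square of radius in $[\varepsilon,1]$.
The cells whose label is not $i$ cover an area at most $\varepsilon$ of $B$.
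Moreover, $\Delta_i(A,V)\leq1/t$ for all rectangles $A\subset V$ such that $V\cup\partial V\subset B$ and $A$ is at least $t^{1/8}$ lattice steps away from $V^c$.
\item[R4.] Consider a fence, a radius $\rho\in[\varepsilon,1]$ and a $1$-Lipschitz function $u$.
Let $Y$ be the set of points $x$ such that $B(x,3\rho)$ is enclosed and $B(x,\rho)$ is not $i$-pure.
Let $d$ be the measure of the $\rho$-neighborhood of $u(Y)$.
Then the $i$-cost of the fence is at least $c_0\rho^{1/3}d^{2/3}$.
In particular, it is at least $c_0\rho$ if $Y$ is not empty.
\end{description}
\end{definition}

A regular window may well contain both phases.
This is why regularity can be likely under every boundary condition:

\begin{proposition}\label{prop:regular}
One can choose $c_0\in(0,1]$ such that, for any $\varepsilon$ and any large enough $s$, the window $B(z,10)$ is irregular with probability $O(t^{-10})$, uniformly in the spins outside $B(z,20)$.
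\end{proposition}

\begin{proof}
Let $P$ be the distribution in $B(z,20)$ with any boundary condition.
There are polynomially many squares and rectangles, and all the bounds below beat any power of $t$, so that we can treat them one at a time.\\

{\bf R1.}
In a large enough square made of cells, the expected proportion of labels $0$ is at most $2/s$ for every boundary condition.
Otherwise, by averaging over translations in $s\mathbb{Z}^2$ and passing to a limit, we would get a periodic Gibbs measure giving probability at least $2/s$ to the label $0$.
No convex combination of $\mu_+$ and $\mu_-$ does so.
Now tile the plane with such squares, condition on their sides, and apply Hoeffding's inequality.\\

{\bf R2.}
Given the grid, the expected mean of $f$ on the core of a cell with label $i$ is $i+O(s^{-1/2})$.
The cores miss a proportion $O(s^{-1/2})$ of the sites, and the labels $0$ have proportion $O(1/s)$ by the previous step.
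Hoeffding's inequality again applies.\\

{\bf R3.}
Condition on the spins outside $2B$.
If $B$ is $i$-pure, the law in $B$ is within $e^{-m\varepsilon t/3}$ of $\mu_i$, so it suffices to work under $\mu_i$.
The second property follows from \eqref{eq:delta}.
For the first one, split the cells of $B$ into $O(t)$ classes, each made of order $t$ cells which are $\sqrt{t}$ lattice steps apart.
By \eqref{eq:mix}, the labels in a class are independent up to an error $e^{-m\sqrt{t}/2}$, and Hoeffding's inequality applies to each class.\\

{\bf R4: a cheap fence does not enclose a rare event.}
A fence has at most $n=t/(\varepsilon s)$ cells, and the number of fences is at most $16^n$ times a power of $t$.
Fix a fence and let $V$ be the set of enclosed sites.
Let $E$ be an event in $V$ such that $\mu_i(E)\leq e^{-\kappa t}$, where $\kappa\geq m\varepsilon/4$.
We claim that, for some $c'>0$ depending only on $c$ and for large $s$,
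\begin{equation}\label{eq:fence}
P\big(E\textrm{ holds and the $i$-cost is at most }c'\kappa\big)\leq100^{-n}.
\end{equation}
The event $F=\{P_V^\xi(E)>e^{-\kappa t/2}\}$ depends only on the spins on the fence.
Both $\mu_i(F)$ and $P(E\setminus F)$ are at most $e^{-\kappa t/2}$.

Let $\xi$ have law $P$, conditioned on grid spins for which the cost is at most $c'\kappa$.
Let $\xi'$ have law $\mu_i$, conditioned on the event that at most $2n/s$ cells of the fence do not have label $i$.
This event has probability at least $1/2$.
Given both grids, couple $\xi$ and $\xi'$ optimally in each core, independently.
In a cell with label $i$ for both, they differ on the core with probability at most $2/s$.
This happens in more than $n/\sqrt{\log s}$ cells of the fence with probability at most $2^n(2/s)^{n/\sqrt{\log s}}$.

The fence has at most $Cs$ sites in each core, and at most $Cn\sqrt{s}$ sites outside the cores of its cells.
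Outside the above exceptional event, $\xi$ and $\xi'$ thus agree on the fence except on a set $X$, taken among $2^n$ possible sets, with
$$
|X|\leq Cc'\kappa t+\frac{Ct}{\varepsilon\sqrt{\log s}}\leq\frac{\kappa t}{4c}.
$$
By finite energy, the conditional probability of $F$ is at most
$$
2^n(2/s)^{n/\sqrt{\log s}}+2^{n+1}e^{-\kappa t/4}.
$$
Since $\kappa t\geq m\varepsilon^2sn/4$, this proves \eqref{eq:fence}.\\

{\bf R4: many impure squares form a rare event.}
Assume that $Y$ is not empty and set $q=\max(1,\lfloor(d/(52\rho))^{1/3}\rfloor)$.
If $q=1$, pick one point of $Y$.
Otherwise, a maximal $12q\rho$-separated subset of $u(Y)$ has at least $d/(26q\rho)\geq2q^2$ elements.
Order them, form groups of $q$ consecutive ones, and keep every other group.
We get $q$ groups of $q$ points of $Y$.
The squares of radius $3\rho$ about these points are $6q\rho$ apart, and $12q^2\rho$ apart if they are in different groups.

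For such a family of points, let $E$ be the event that none of the squares of radius $\rho$ about them is $i$-pure.
By \eqref{eq:mix}, the $\mu_i$-probability of this for one group is at most
$$
e^{-mq\rho t/2}+Cqt^2e^{-6mq\rho t}\leq e^{-mq\rho t/3}.
$$
Applying \eqref{eq:mix} between the groups then gives $\mu_i(E)\leq e^{-mq^2\rho t/4}$.
As $q$ is bounded in terms of $\varepsilon$, there are polynomially many families.
We sum \eqref{eq:fence}, with $\kappa=mq^2\rho/4$, over the fences and the families.
Since $q^2\rho$ is at least an absolute constant times $\rho^{1/3}d^{2/3}$, this yields R4.
\end{proof}

\section{A single scale}
\label{sec:one}

This section is deterministic.
It shows that, in a regular window, a small square occupied by a phase is joined by a corridor of this phase to a larger square.\\

The argument runs roughly as follows.
By R4, the phase $-i$ cannot surround a square of the phase $i$.
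By duality, many disjoint paths escape from this square while avoiding the label $-i$.
As there are only two phases, they mostly have the label $i$.
Two nearby paths then form a cheap fence, and R4 shows that the sector between them is pure.
This gives a thin corridor.
A second application, starting from this corridor, gives a wide one.\\

A quantity is {\bf negligible} if it tends to $0$ with $\varepsilon$, uniformly over the regular windows, the other parameters being fixed.
A set is {\bf $i$-clean} if the cells whose label is not $i$ cover a negligible area of it.
By R3, an $i$-pure square is $i$-clean, and an $i$-clean square is not $(-i)$-pure.

\begin{lemma}\label{lem:corridor}
There is $c_1>0$ with the following property.
Let $B(0,4)$ lie in a regular window.
Let $\gamma_0\subset B(0,1)$ be a simple closed path and $A$ a connected set strictly inside it.
Assume that every fence enclosing $A$ has $(-i)$-cost at least $\phi\in(0,1]$.
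Then there is a path $p$ from $\gamma_0$ to the sides of $B(0,4)$ such that, for any fixed $\rho\leq c_1\phi^{3/2}$ and small $\varepsilon$:
\begin{enumerate}
\item $B(x,\rho)$ is $i$-pure for each $x\in p$ with $2\leq|x|\leq3$;
\item if $\gamma_0$ has bounded length and negligible $i$-cost, the same holds for each $x\in p$ with $|x|\leq3$ and $d(x,\gamma_0)>3\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Many paths.}
Let $M=\lceil\varepsilon^{-1/4}\rceil$.
Call a cell {\em open} if its label is not $-i$, or if the index of its row or of its column is a multiple of $M$.
By R1, the open cells whose label is not $i$ have negligible area.

Consider a self-avoiding closed track around $A$ with fewer than $\phi t/s$ open cells.
It has at most $M^2$ cells between two consecutive open ones, so its length is at most $1/\varepsilon$.
It is thus a fence with $(-i)$-cost less than $\phi$, which is excluded.
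By planar duality and Menger's theorem, there are $\lceil\phi t/s\rceil$ disjoint paths of open cells across the annulus between $\gamma_0$ and the sides of $B(0,4)$.\\

{\bf A thin sector.}
These paths are cyclically ordered.
Split them into $K$ bundles of consecutive paths, of equal sizes up to rounding, where $K$ is chosen below.
One bundle spans a sector of area at most $C/K$.
In its first quarter and in its last quarter, averaging gives paths $p'$ and $p''$ of length at most $C/\phi$ and of negligible $i$-cost.
Let $p$ be the middle path of the bundle and $\Omega$ the sector between $p'$ and $p''$ which contains it.

To go from $p$ to $p'$ or $p''$ within the annulus, one must cross a quarter of the bundle.
Hence, if $x\in p$ and $\rho\leq\phi/(30K)$, the square $B(x,3\rho)$ lies in $\Omega$ as soon as it lies in the annulus.\\

{\bf Cleaning the sector.}
For the first claim, set $u(x)=\big||x|-5/2\big|$.
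For the second one, set $u(x)=\max(|x|-5/2,0)$.
We consider the levels $h\in[0.7,1]$ for which $\{u=h\}$ is the drawing of one or two closed paths.
Let $\ell(h)$ be the $i$-cost of the part of $\{u=h\}$ in $\Omega$.
This part, together with $p'$, $p''$ and, for the second claim, $\gamma_0$, is a fence.
It encloses $\Omega\cap\{u<h\}$, and its $i$-cost exceeds $\ell(h)$ by a negligible amount.

By averaging, there is $h_0\in[0.9,1]$ with $\ell(h_0)\leq\ell_0:=C/K$.
Set $\ell_k=4^{-k}\ell_0$ and $d_k=2^{-k}/10$.
Assuming $\ell(h_k)\leq\ell_k$, we find $h_{k+1}\in[h_k-d_k,h_k]$ such that $\ell(h_{k+1})\leq\ell_{k+1}$.

Define $\rho_k$ by $c_0\rho_k^{1/3}(d_k/4)^{2/3}=2\ell_k$.
Then $\rho_k=C\ell_k^3/d_k^2$, which is less than $d_k/16$ if $K$ is large.
Apply R4 to the fence at level $h_k$, with radius $\rho_k$: the $\rho_k$-neighborhood of $u(Y)$ has measure less than $d_k/4$.
The levels of $[h_k-d_k,h_k-4\rho_k]$ outside this neighborhood thus fill a measure at least $d_k/2$.
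A point of $\Omega$ at such a level is either within $3\rho_k$ of $p'\cup p''$, or the center of an $i$-pure square of radius $\rho_k$.
The points of the first kind cover an area at most $C\rho_k/\phi$.
Those of the second kind are covered by boundedly many $i$-pure squares, so they form an $i$-clean set.
One of these levels therefore satisfies
$$
\ell(h_{k+1})\leq\frac{C\rho_k}{\phi d_k}\leq\frac{C\ell_k^3}{\phi d_k^3}\leq\frac{C}{\phi K^2}\,\ell_k.
$$
This is at most $\ell_{k+1}$ if $K$ is a large enough constant times $\phi^{-1/2}$.

All the $h_k$ are at least $0.7$.
After finitely many steps we have $2\ell_k<c_0\rho$.
By R4, a square of radius $\rho$ is then $i$-pure whenever its triple lies in $\Omega\cap\{u<0.7\}$.
Since $\phi/(30K)$ is of order $\phi^{3/2}$, both claims follow.
\end{proof}

Given $\eta$ and $\delta$, call a set {\bf $i$-full} if the mean of $if$ exceeds $1-\eta$ on every square of radius at least $\delta$ that it contains.

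\begin{proposition}\label{prop:grow}
There are positive $\eta\leq1/200$, $\delta\leq r\leq1/100$ and $\varepsilon$ such that the following hold if the window $B(0,10)$ is regular.
\begin{description}
\item[(a)] If $\delta\leq\rho\leq1$ and the mean of $if$ on $B(0,\rho)$ is at least $1-2\eta$, then $B(0,\rho/8)$ is $i$-pure and $i$-full.
\item[(b)] For some sign $i$ and some $x$ with $|x|\leq2$, the square $B(x,2r)$ is $i$-full.
\item[(c)] If the mean of $if$ on $B(0,r)$ is at least $1-2\eta$, then there is a curve in $B(0,4)$, from $0$ to a point $x$, such that its $2\delta$-neighborhood and $B(x,17r)$ are $i$-full.
\end{description}
\end{proposition}

\begin{proof}
We set $\eta=c_0/200$, then choose $r$, $\delta$ and $\varepsilon$ small enough, in this order.
By R2, it suffices to prove the statements with ``clean'' instead of ``full''.\\

{\bf (a)}
By R2, the labels other than $i$ cover an area at most $8\eta\rho^2+\varepsilon$ of $B(0,\rho)$.
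Some square path about $0$, of radius between $\rho/2$ and $\rho$, thus has $i$-cost less than $c_0\rho/8$.
Apply R4.\\

{\bf (b)}
If $B(0,1/4)$ is $(-)$-pure, take $x=0$.
Otherwise, by R4, Lemma~\ref{lem:corridor} applies with $i=+$, $A=B(0,3/4)$ and $\phi=c_0/4$.
Its first claim gives $x$.\\

{\bf (c)}
By (a), $B(0,r/8)$ is $i$-clean.
Some square path $\gamma_0$ about $0$, of radius between $r/20$ and $r/10$, thus has negligible $i$-cost.
Since $B(0,r/100)$ is not $(-i)$-pure, Lemma~\ref{lem:corridor} applies with $A=B(0,3r/100)$ and $\phi=c_0r/100$.
Stop the path $p$ when it first reaches $|x|=3$.
Its $2\delta$-neighborhood is $i$-clean: use the second claim with $\rho=3\delta$ away from $\gamma_0$, and the square $B(0,r/8)$ near $\gamma_0$.

Let $z$ be the last point of $p$ with $|z|=2$, and let $\pi$ be the part of $p$ from $z$ to the first later point at distance $1/2$ from $z$.
By the first claim, the squares of radius $\delta_1=c_1(c_0r/100)^{3/2}$ centered on $\pi$ are $i$-pure.

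Take a $\delta_1/10$-net of $\pi$ and the squares of radius $h$ centered on this net.
Their union has a connected interior, so its outer boundary is a simple closed path $\gamma_0'$ of bounded length.
By averaging, $\gamma_0'$ has negligible $i$-cost for some $h\in[\delta_1/4,\delta_1/2]$.
Let $A'$ be the $3\delta_1/100$-neighborhood of $\pi$.
No square of radius $\delta_1/100$ centered on $\pi$ is $(-i)$-pure.
By R4 with $u(x)=|x-z|$, every fence enclosing $A'$ has $(-i)$-cost at least
$$
\phi'=c_0(\delta_1/100)^{1/3}(1/2)^{2/3},
$$
which is of order $r^{1/2}$.

Apply Lemma~\ref{lem:corridor} around $z$ to $\gamma_0'$, $A'$ and $\phi'$, and stop the new path at its first point $x$ with $|x-z|=2$.
As before, its $2\delta$-neighborhood is $i$-clean.
The square of radius $c_1\phi'^{3/2}$ about $x$ is $i$-pure.
This radius is of order $r^{3/4}$, hence larger than $17r$ for small $r$.
The required curve goes straight from $0$ to the start of $p$, follows $p$, joins the start of the new path inside one of the squares of the net, and follows this path to $x$.
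\end{proof}

\section{All the scales}
\label{sec:all}

We now prove Theorem~\ref{th:main}.
The constants $\eta,r,\delta,\varepsilon,s$ are fixed, lengths are again counted in lattice steps, and $t_j=16^j$.
Two lemmas are needed, whose proofs are postponed until after that of the theorem.
They involve a constant $L$ and a lowest level $j_0$.

\begin{definition}[network]
A {\em network} is a finite family of horizontal or vertical segments.
Each one has a {\em level} $j\geq j_0$, a length at most $t_j$, and a {\em sleeve}, formed by the sites within distance $4t_j^{3/4}$ of it.
There are at most $L$ segments of each level, and a sleeve of level $j$ meets at most $L$ sleeves of level $j$ or more.

The network is {\em $i$-typical} in a configuration if, for each sleeve of level $j$, one has $\Delta_i(A,V)\leq1/t_j$ for all rectangles $A\subset V$ in this sleeve with $d(A,V^c)\geq t_j^{1/8}$.
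\end{definition}

\begin{definition}[cut]
A {\em cut} is a closed nearest-neighbor walk $\Gamma$ with non-zero winding number around the origin, together with a partition of its sites into $\Gamma_+$, $\Gamma_-$ and $X$.
Here $|X|\leq Lt_{j_0}$, each $\Gamma_i$ is the union of a given network, and the unions $D_+$ and $D_-$ of the sleeves of these two networks are at distance at least $2$.
\end{definition}

Given a cut, let $D=D_+\cup D_-$ and let $W$ be the union of $D$ and the $3$-neighborhood of $X$.
It contains the $3$-neighborhood of $\Gamma$.
Let $U$ be the component of the origin in $\mathbb{Z}^2\setminus\Gamma$, two sites being adjacent if they are at distance $1$.
This set is finite.
The {\bf inside} and the {\bf outside} of the cut are
$$
I=U\setminus W\qquad\textrm{and}\qquad O=\mathbb{Z}^2\setminus(U\cup W).
$$
Let $G$ be the event that the network of $\Gamma_i$ is $i$-typical for both signs.

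\begin{lemma}\label{lem:cut}
There is $L$ such that the following holds for all large $j_0$.
For any Gibbs measure $\nu$ and any finite set $\Lambda_0$, there are a finite box $\Lambda$, an event $\mathcal{G}$ with $\nu(\mathcal{G})\geq0.999$, and a partial map $\sigma$ from configurations to cuts, which depends only on the spins in $\Lambda$, such that for $\xi\in\mathcal{G}$:
\begin{enumerate}
\item $\sigma(\xi)$ is defined, $\Lambda_0\subset I$, and $\Lambda$ contains $U\cup W$ and its boundary;
\item $\xi$ belongs to the event $G$ of this cut;
\item if $|w|\leq1$ and $\xi'$ agrees with $\xi$ on $O$ and with $T_w\xi$ on $I+w$, then $\sigma(\xi')=\sigma(\xi)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:network}
Given $L$, the following holds for all large $j_0$.
Consider a network, the union $D$ of its sleeves, and an event $E$ which depends on the spins within distance $1$ of its segments.
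For every boundary condition $\xi$,
$$
P_D^\xi(E\textrm{ holds and the network is $i$-typical})\leq\mu_i(E)+0.01.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $L$ and $j_0$ suitable for both lemmas.
Let $\nu$ be an extremal Gibbs measure and $v$ a vector of the standard basis.
It suffices to show that $\nu$ is invariant under $T_v$.
Let $E$ be an event which depends on a finite set $\Lambda_0$, and apply Lemma~\ref{lem:cut}.\\

{\bf Ready configurations.}
For a given cut, let $\mathcal{Y}$ be the set of configurations which agree outside $W$ with a configuration of $\mathcal{G}$ having this cut.
By the third property with $w=0$, they all have this cut.
The sets $\mathcal{Y}$ are thus disjoint.
They cover $\mathcal{G}$, and each $\mathcal{Y}\setminus G$ is disjoint from $\mathcal{G}$.

Call $\xi\in\mathcal{Y}$ {\em ready} if $P_D^\xi(G)\geq0.99$.
Since $\mathcal{Y}$ does not depend on the spins in $D$, Markov's inequality shows that its other elements have measure at most $100\,\nu(\mathcal{Y}\setminus G)$.
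Summing over the cuts, we see that the ready configurations have measure more than $1/2$.\\

{\bf Overlap on the cut.}
Fix a ready $\xi$ and let $\omega$ have law $P_D^\xi$.
Its restrictions to $D_+$ and $D_-$ are independent.
By Lemma~\ref{lem:network}, its law within distance $1$ of $\Gamma_i$ is within $0.02$ of $\mu_i$.
As $\mu_i$ is translation-invariant, the laws of $\omega$ and $T_v\omega$ on $\Gamma_+\cup\Gamma_-$ are within $0.08$ of each other.

Now let $\omega$ have law $P_W^\xi$, and denote by $\pi_0$ and $\pi_1$ the laws of $\omega$ and $T_v\omega$ on $\Gamma$.
By finite energy, the spins of $W\setminus D$ are those of $\xi$ with probability at least $e^{-C|X|}$.
Prescribing the spins of $\omega$ or $T_v\omega$ on $X$, given those on $\Gamma_+\cup\Gamma_-$, costs a further factor $e^{-c|X|}$.
Hence
$$
\sum_\zeta\min(\pi_0(\zeta),\pi_1(\zeta))\geq\alpha,
$$
where $\alpha>0$ depends on $Lt_{j_0}$, but neither on $\xi$ nor on $\Lambda_0$.\\

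{\bf Shifting the inside.}
Put $T_{av}\xi$ on $O+av$ and $T_{bv}\xi$ on $I+bv$, and let $Z(a,b)$ be the partition function of the remaining sites.
By translation invariance, $Z(1,1)=Z(0,0)$ and $Z(1,0)=Z(0,-1)$.
Since $\Gamma$ separates $U$ from the other sites, for $a,b\in\{0,1\}$ one has
$$
Z(a,b)=\sum_\zeta Z^{\rm out}_a(\zeta)Z^{\rm in}_b(\zeta)
\qquad\textrm{and}\qquad
\pi_a=\frac{Z^{\rm out}_aZ^{\rm in}_a}{Z(0,0)},
$$
where $\zeta$ ranges over the configurations on $\Gamma$.
The Cauchy--Schwarz inequality gives
$$
Z(0,1)Z(0,-1)\geq Z(0,0)^2\Big(\sum_\zeta\sqrt{\pi_0(\zeta)\pi_1(\zeta)}\Big)^2\geq\alpha^2Z(0,0)^2.
$$
For $b\in\{-1,0,1\}$, let $\mathcal{C}_b$ be the cylinder of the configurations equal to $\xi$ on $O\cap\Lambda$ and to $T_{bv}\xi$ on $I+bv$.
The energy within $I+bv$ does not depend on $b$, so that $\nu(\mathcal{C}_b)$ is proportional to $Z(0,b)$.
We get
\begin{equation}\label{eq:shift}
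\nu(\mathcal{C}_1)+\nu(\mathcal{C}_{-1})\geq\alpha\,\nu(\mathcal{C}_0).
\end{equation}

{\bf Summing.}
By the third property, a configuration in $\mathcal{C}_b$ has the same cut as $\xi$.
It thus determines $I$ and $O$, and then $\mathcal{C}_0$.
For a fixed $b$, distinct cylinders $\mathcal{C}_0$ therefore yield disjoint cylinders $\mathcal{C}_b$.
If $\xi\in E$, then $\mathcal{C}_b\subset T_{bv}E$.
Summing \eqref{eq:shift} over the cylinders of the ready configurations in $E$ gives
$$
\nu(T_vE)+\nu(T_{-v}E)\geq\alpha\,(\nu(E)-1/2).
$$
This holds for every local event with the same $\alpha$, hence for every event.
If $\nu$ were not invariant under $T_v$, it would be singular with respect to its translates by $v$ and $-v$.
Some event $E$ with $\nu(E)=1$ would then make the left-hand side vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
The cut is built from a large scale down to $t_{j_0}$ by a procedure which reads only means of $f$.
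Such means hardly change when the inside is shifted, and this will give the third property.\\

{\bf Hubs and anchors.}
Choose $J>j_0$ with $\Lambda_0\subset B(0,t_J)$ and set $\Lambda=B(0,300t_J)$.
Let $\lambda\leq\delta/400$ be a power of $1/2$ and let $\mathbb{L}_j=\lambda t_j\mathbb{Z}^2$.
The {\em big} and {\em small} squares of level $j$ are centered on $\mathbb{L}_j$ and have radius $rt_j$ and $\delta t_j$ respectively.
Given thresholds $\theta_j\in[\eta,2\eta]$, such a square is {\em bright}, with sign $i$, if the mean of $if$ on it exceeds $1-\theta_j$.
A {\em hub} is a bright big square; distances between hubs refer to their centers.

A {\em chain} of level $j$ is a self-avoiding walk on $\mathbb{L}_j$ from the center of a hub of level $j$ to the center of a hub of level $j+1$.
It must stay within $5t_j$ of its start, and the small squares centered on it must be bright, with the same sign as both hubs.
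An {\em anchor} of level $j$ is a sequence of hubs of levels $j,\ldots,J$ joined by chains.
Its last hub is its {\em root}.

A {\em link} of level $j$ is an ordered pair of anchors of level $j$ whose first hubs are within $6t_j$ of each other.
Its {\em position} is the center of the first of these two hubs.
We view a link as the segment from its first root to its second one.
Step $j$ will produce a closed polygon of at most $N$ links of level $j$, with non-zero winding number around the origin.
Here $N$ is the number of points of $\mathbb{L}_J$ in $\mathcal{R}_J:=B(0,200t_J)$, which does not depend on $J$.
Choices are made according to a fixed order, and the procedure fails if a required object does not exist.\\

{\bf First step.}
Read which squares of level $J$ contained in $\mathcal{R}_J$ are bright, and their signs.
Place points at spacing $t_J$ along the sides of $B(0,100t_J)$, choose a hub within $2.5t_J$ of each one, and link consecutive hubs.\\

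{\bf Next steps.}
For $j=J-1,\ldots,j_0$, let $\mathcal{R}_j$ be the union of the squares of radius $10t_{j+1}$ about the positions of the links of level $j+1$.
Read the squares of level $j$ contained in $\mathcal{R}_j$.
Choose a chain from each hub of level $j$ within $8t_{j+1}$ of one of these positions.

For each link of level $j+1$, place points at spacing at most $t_j$ along the segment between its two first hubs.
At the two ends, take the concentric hubs of level $j$, with one-point chains followed by the old anchors.
At each other point, choose a hub within $2.5t_j$ and follow the chosen chains to get an anchor.
Replace the link with the sequence of links between consecutive anchors.

Each new position is within $7t_{j+1}$ of an old one.
This has three consequences.
First, $\mathcal{R}_j\subset\mathcal{R}_{j+1}$.
Second, a chosen chain ends within $9t_{j+1}$ of a position of level $j+1$, hence in $\mathcal{R}_J$ if $j+1=J$, and within $8t_{j+2}$ of a position of level $j+2$ otherwise.
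The chosen chains can therefore be followed up to a root.
Third, all positions stay within $10t_J$ of the sides of $B(0,100t_J)$.

A link and its replacement, with their anchors, lie within $8t_J$ of its position, so the winding number is unchanged.
If the polygon visits a root twice, it splits into two closed polygons, one of which has non-zero winding number.
We keep this one and repeat, until at most $N$ links remain.\\

{\bf The cut.}
We move the chains slightly, so that the large ones avoid the places where small squares were read.
Fix $J_0$ such that $10\cdot16^{-J_0}\leq\lambda/(10N)$.
For $j\geq j_0+J_0$, the pigeonhole principle gives an integer $o_j\in[0,\lambda t_j)$ such that the horizontal and vertical lines through $\mathbb{L}_j+(o_j,o_j)$ stay at distance $\lambda t_j/(5N)$ from the positions of level $j-J_0$.
They then stay at distance $\lambda t_j/(10N)$ from $\mathcal{R}_k$ for all $k<j-J_0$.
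For smaller $j$, set $o_j=0$.

Consider the anchors of the final polygon.
Translate each of their chains of level $j$ by $(o_j,o_j)$.
If it ended at $x$, extend it from $x+(o_j,o_j)$ to $x+(o_{j+1},o_{j+1})$ by one horizontal and one vertical segment.
The edges of these chains and these extensions are our segments of level $j$.
Those of sign $i$ form $\Gamma_i$.
In each link, join the two free ends by a shortest lattice walk, and let $X$ be the set of new sites.
We get a closed walk $\Gamma$ with the same winding number as the polygon.
The set $W$ avoids $B(0,70t_J)$ and lies in $B(0,130t_J)$.

A segment of level $j$ lies within $17\lambda t_j$ of the center of a bright small square $B\subset\mathcal{R}_j$ of the same sign.
For large $j_0$, its $5t_j^{3/4}$-neighborhood thus lies in $\frac18B$.
Moreover,
\begin{equation}\label{eq:avoid}
\textrm{a sleeve of level $k>j+J_0$ is at distance at least $\sqrt{t_k}$ from $\mathcal{R}_j$.}
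\end{equation}
The bounds required of a cut therefore hold for some $L$ depending only on $N$, $\lambda$ and $J_0$.
If $D_+$ and $D_-$ are at distance at least $2$, this defines $\sigma(\xi)$.\\

{\bf The event $\mathcal{G}$.}
Call step $j$ {\em stable} if each mean that it reads differs from $\pm(1-\theta_j)$ by more than $t_j^{-1/8}$.
Call it {\em regular} if all the windows of scale $t_j$ centered in $\mathcal{R}_j$ are regular.
A regular step does not fail.
Indeed, after rounding to $\mathbb{L}_j$ or $\mathbb{L}_{j+1}$, Proposition~\ref{prop:grow} provides the concentric hubs by (a), the other hubs by (b), and the chains by (c).
Let $\mathcal{G}$ be the event that all the steps are stable and regular.

Draw the thresholds independently and uniformly.
Step $j$ reads a bounded number of squares, which do not depend on $\theta_j$.
It is thus unstable with probability at most $Ct_j^{-1/8}$.

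Next, for fixed thresholds, we bound the probability that step $j$ is irregular after successful and stable steps.
If $2j\geq J$, then $\mathcal{R}_J$ has at most $Ct_j^4$ sites, and Proposition~\ref{prop:regular} gives the bound $Ct_j^{-6}$.
Assume $2j<J$.
For a site $z$, let $S_z$ be the event that the steps $k>2j$ succeed, are stable, and yield $z\in\mathcal{R}_{2j}$.
Let $S_z'$ be the set of configurations which agree outside $B(z,20t_j)$ with an element of $S_z$.
A change in this square alters a mean of level $k>2j$ by at most $Ct_j^2/t_k^2<t_k^{-1/8}$.
Hence $z\in\mathcal{R}_{2j}$ still holds on $S_z'$, and
$$
\sum_z\nu(S_z')\leq\max|\mathcal{R}_{2j}|\leq Ct_j^4.
$$
As $S_z'$ depends only on the spins outside $B(z,20t_j)$, Proposition~\ref{prop:regular} again gives the bound $Ct_j^{-6}$.

These bounds are summable in $j$, uniformly in $J$ and $\nu$.
For large $j_0$, we can thus fix thresholds such that $\nu(\mathcal{G})\geq0.999$.\\

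{\bf The three properties.}
Let $\xi\in\mathcal{G}$.
By Proposition~\ref{prop:grow}(a), the $5t_j^{3/4}$-neighborhood of a segment of level $j$ and sign $i$ lies in an $i$-pure square.
By R3, both networks are typical.

Assume that two sleeves of opposite signs and of levels $j\leq k$ are within distance $1$.
Then $k\leq j+J_0$ by \eqref{eq:avoid}, and the two pure squares contain a common square $V$ of radius $t_j^{3/4}/2$ with its boundary.
By R3, both $\Delta_+(\frac12V,V)$ and $\Delta_-(\frac12V,V)$ are at most $1/t_j$.
This is impossible for large $j_0$, because $\mu_+(f)\neq\mu_-(f)$.
The first two properties follow.

Finally, let $\xi'$ be as in the third property and let $B$ be a square read at step $j$.
In the sum of the translates of $f$ over $B$, the terms supported in $O$ are the same for $\xi$ and $\xi'$.
Those supported in $I$ are merely moved by $w$, which changes the sum by $O(t_j)$.
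The others are within bounded distance of $W$, and there are $O(t_j^{7/4})$ of them by \eqref{eq:avoid}.
The mean thus changes by at most $Ct_j^{-1/4}<t_j^{-1/8}$.
By stability, all the steps have the same outcome for $\xi$ and $\xi'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:network}]
Write $\mu$, $\Delta$ and $P$ for $\mu_i$, $\Delta_i$ and $P_D^\xi$.
Order the segments $S_1,\ldots,S_n$ by decreasing level.
If $S_k$ has level $j$, set $\tau_k=t_j$ and $w_k=\tau_k^{3/4}$.
Let $S_k[a]$ be the rectangle of sites within distance $a$ of $S_k$.
For $l\leq k$, set
$$
a_{l,k}=2w_l-2(k-l+1)\sqrt{\tau_l}
\qquad\textrm{and}\qquad
M_k=\bigcup_{l\leq k}S_l[a_{l,k}].
$$
Since $k-l+1\leq L\log\tau_l$, we have $a_{l,k}\geq w_l$ for large $j_0$.
Let $G_k$ be the event that the first $k$ segments form an $i$-typical network.
We prove by induction that, for every event $E$ in $M_k$,
\begin{equation}\label{eq:induction}
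P(G_k\cap E)\leq\mu(E)+e_k,
\qquad\textrm{where}\quad e_k=\sum_{l\leq k}\frac{5}{\tau_l}.
\end{equation}
This suffices, since $e_n\leq6L/t_{j_0}$.
The case $k=0$ is trivial.\\

{\bf Splitting the boundary.}
Let $V=\bigcup_{l\leq k}S_l[a_{l,k}+\sqrt{\tau_l}]$.
Then $\partial V\subset M_{k-1}\cup S_k[2w_k]$.
In the sleeve of $S_k$, the set $\partial V$ lies on the sides of at most $L$ rectangles, so it has at most $C\tau_k$ sites there.
Let $g=\lceil\tau_k^{1/8}\rceil$.
By the pigeonhole principle, there is $b\in[2w_k,3w_k]$ such that the set
$$
X=\partial V\cap\big(S_k[b+2g]\setminus S_k[b]\big)
$$
has at most $C\tau_kg/w_k\leq C\tau_k^{3/8}$ sites.
The rest of $\partial V$ consists of
$$
A_1=\partial V\setminus S_k[b+2g]\subset M_{k-1}
\qquad\textrm{and}\qquad
A_2=\partial V\cap S_k[b].
$$

{\bf Bad boundary conditions are rare under $\mu$.}
Let $F=\{\Delta(M_k,V)>1/\tau_k\}$.
By \eqref{eq:delta},
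$$
\mu(F)\leq C\tau_k\sum_{l\leq k}\tau_l^2e^{-m\sqrt{\tau_l}}\leq e^{-m\sqrt{\tau_k}/2}.
$$
The event $F^X$ depends only on $A_1\cup A_2$, and finite energy gives $\mu(F^X)\leq\tau_k^{-3}$.
As $A_1$ and $A_2$ are $2g$ apart, \eqref{eq:mix} yields $\mu_{A_1}\otimes\mu_{A_2}(F^X)\leq2\tau_k^{-3}$.
Let $F_1$ be the set of configurations on $A_1$ whose section in $F^X$ has $\mu_{A_2}$-measure more than $1/\tau_k$.
Then $\mu(F_1)\leq2\tau_k^{-2}$.\\

{\bf They are also rare under $P$.}
By induction, $P(G_{k-1}\cap F_1)\leq2\tau_k^{-2}+e_{k-1}$.
On $G_k$ we have $\Delta(S_k[b],S_k[b+g])\leq1/\tau_k$.
This inequality and the event $F_1$ depend only on the spins outside $S_k[b+g]$.
Given these spins, if the inequality holds and $F_1$ does not, then $F^X$ has probability at most $2/\tau_k$.
Hence
$$
P(G_k\cap F)\leq e_{k-1}+4/\tau_k.
$$
Last, conditioning on the spins outside $V$ gives $P(E\setminus F)\leq\mu(E)+1/\tau_k$ for every event $E$ in $M_k$.
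Adding these two bounds proves \eqref{eq:induction}.
\end{proof}

\end{document}
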